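\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,enumerate}

\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\ql}{\overline{\bQ}_\ell}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\gh}{\widehat{\Ga}}
\newcommand{\abs}[1]{\vert #1\vert}
\newcommand{\ti}[1]{\widetilde{#1}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
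\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fdim}{\operatorname{fdim}}
\newcommand{\mbr}{\medbreak}

\newtheorem*{thmnn}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defin}[thm]{Definition}

\title[Dual varieties for unipotent groups]{Dual varieties and Fourier transforms for unipotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Fix a prime $p$ and an algebraic closure $\bF$ of $\bF_p$. Finite fields are regarded as subfields of $\bF$. The ground field is $\bF_q$, and $\Fr$ is the automorphism $x\mapsto x^q$ of $\bF$. We also fix a prime $\ell\neq p$ and identify $\ql$ with $\bC$.

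\mbr

Let $G$ be a connected unipotent group over $\bF_q$. Put $\Ga_n=G(\bF_{q^n})$, and write $\gh_n$ for the set of irreducible characters of $\Ga_n$. In \cite{base}, Boyarchenko organizes the geometric character theory of $G$ around three problems.
\begin{enumerate}[(1)]
\item Construct transitive, $\Fr$-equivariant base change maps
\[
T_m^n:\gh_m\longrightarrow\gh_n^{\Gal(\bF_{q^n}/\bF_{q^m})}\qquad (m\mid n).
\]
\item Decide whether these maps are injective or surjective.
\item Find a geometric object over $\bF_q$ whose set of $\bF$-points is $\varinjlim\gh_n$.
\end{enumerate}
He constructs injective base change maps for the algebra groups $1+A$, where $A$ is a nilpotent associative algebra. Problem (3) is left open for these groups as well. It is solved by Serre duality if $G$ is commutative, and by the orbit method if the nilpotence class of $G$ is less than $p$ (see \cite{intro}). Neither applies, for example, to unitriangular matrices of size greater than $p$.

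\mbr

Problem (3) is not given a precise form in \cite{base}, and a bijection alone would say little. The characters of the groups $\bF_{q^n}^\times$ can be matched with the points of $\bG_m$ by counting, although Kummer sheaves do not vary in an algebraic family. We therefore ask that the geometric object carry a universal family.

The members of this family will be the {\em character sheaves} on $G$, which were predicted by Lusztig \cite{lusztig} and constructed by Boyarchenko and Drinfeld \cite{foundations}. They are perverse objects of the conjugation-equivariant derived category $\cD_G(G)$, and they fall into finite sets called $\bL$-packets. The trace functions of the Frobenius-stable ones form a basis of the space of class functions. Up to scalars, this basis consists of the irreducible characters if $G$ is {\em easy}, that is, if each $g\in G(\bF)$ lies in the neutral component of its centralizer \cite{sheaves}. All algebra groups are easy.

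In this paper a {\em variety} is the perfection of a separated scheme of finite type. Our result is as follows.

\begin{thmnn}
Let $G$ be any connected unipotent group over $\bF_q$. There exist a variety $\Gh=\Gh_1\sqcup\dots\sqcup\Gh_r$ and a constructible $\ell$-adic complex $\cK$ on $G\times\Gh$, both defined over $\bF_q$, with the following properties.
\begin{enumerate}[(a)]
\item The map $\xi\mapsto\cK_\xi$ is a bijection from $\Gh(\bF)$ onto the set of character sheaves on $G$. This determines $\Gh$ up to a unique piecewise isomorphism.
\item The functors $\cD(\Gh_i)\to\cD_G(G)$ with kernel $\cK$ are fully faithful, and $\cD_G(G)$ is glued from the categories $\cD(\Gh_i)$, compatibly with the perverse $t$-structures. In particular, the irreducible equivariant perverse sheaves on $G$ correspond bijectively to the irreducible perverse sheaves on $\Gh$.
\item There are $\Fr$-equivariant bijections $\Gh(\bF_{q^n})\to\gh_n$ which respect $\bL$-packets. They define bijective base change maps with direct limit $\Gh(\bF)$.
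\item If $G$ is easy, these bijections are canonical, and the character attached to $\xi$ is an explicit multiple of the trace function of $\cK_\xi$. If $G$ is an algebra group, the base change maps in (c) are those of \cite{base}.
\end{enumerate}
\end{thmnn}

Part (b) is a Fourier--Deligne transform for noncommutative unipotent groups, under which character sheaves correspond to skyscraper sheaves. We do not assemble the pieces $\Gh_i$ into a connected scheme; already the space of coadjoint orbits is in general only stratified by varieties. We do prove that the set of $\bL$-packets has an intrinsic Noetherian topology, in which it is irreducible and stratified by varieties (Theorem \ref{t:dual}). We also obtain formulas for the character degrees of $\Ga_n$ that are uniform in $n$ (Corollary \ref{c:degrees}). For groups that are not easy, the bijections in (c) involve choices, and Proposition \ref{p:example} shows that this cannot be avoided.

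\mbr

The main tool is a $G$-variety $X$ which takes the place of the dual of the Lie algebra. Its points are certain pairs consisting of a connected subgroup of $G$ and a multiplicative local system on it. We obtain $X$ from a point by repeatedly stratifying and passing to a bundle of affine spaces. At the level of sheaves, the first operation is a recollement and the second is a partial Fourier transform.

\mbr

Several ideas come from earlier work. The canonical reduction of a representation of a nilpotent group to a Heisenberg representation is due to Drinfeld (see \cite{base,intro}). Its geometric version, for one representation or one idempotent at a time, leads to the admissible pairs of \cite{characters,foundations}, and our terminal pairs are admissible pairs of a special kind. What we prove about a single orbit in $X$ (Lemma \ref{l:orbit} and \S\ref{ss:packets}) recovers results of \cite{foundations} and of Deshpande \cite{heisenberg}. The surjectivity of the maps of \cite{base} could already be deduced from \cite{sheaves} by counting, and Shintani descent for unipotent groups is treated in \cite{shintani}. In these papers the character sheaves form a set. The new points here are that this set is of finite type, that it carries a universal family, and that the whole category $\cD_G(G)$ decomposes over it. For commutative groups in characteristic zero, a moduli space of de Rham character sheaves was recently constructed by Ribeiro \cite{ribeiro}.

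\section{Terminal pairs}\label{s:terminal}

\subsection{Notation and terminology}\label{ss:notation}
All schemes are perfect. In particular $G$, $\bG_a$ and $\bA^d$ are replaced by their perfections, and ``smooth'' means perfectly smooth. This affects neither \'etale sheaves nor points over perfect fields, and the usual theory of algebraic groups applies; see \cite[Appendix A]{characters}. We write $(g,h)=ghg^{-1}h^{-1}$, and $L^\circ$ is the neutral component of a group $L$. Over a perfect field, a connected unipotent group is an affine space and has no nontrivial torsors over affine varieties. If it is commutative and killed by $p$, it is isomorphic to some $\bG_a^d$.

Let $S$ be an irreducible variety. Its function field $\kappa$ is perfect. To {\em shrink} $S$ is to replace it by a dense open subset. We use Chevalley's theorem and the following facts \cite[\S\S8--9]{ega} freely. Varieties, morphisms and finite \'etale covers over $\kappa$ extend to $S$ after shrinking. A constructible subset of a variety over $S$ whose generic fiber is closed becomes closed after shrinking. For a group variety over $S$, after shrinking, the neutral components of the fibers form an open and closed subgroup scheme with finite \'etale quotient.

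\subsection{Multiplicative classes}\label{ss:mult}
Let $N\to S$ be a smooth group scheme with connected unipotent fibers. Given $\nu\in H^1(N,\bQ_p/\bZ_p)$ and a morphism $f:Y\to N$, we write $\nu(f)$ for $f^*\nu$. We call $\nu$ {\em multiplicative} if $\nu(yy')=\nu(y)+\nu(y')$ on $N\times_SN$. Multiplicative classes correspond to central extensions of $N$ by $\bQ_p/\bZ_p$. These have no nontrivial automorphisms, so they form an \'etale sheaf $N^*$ on perfect $S$-schemes. A fixed embedding $\bQ_p/\bZ_p\hookrightarrow\ql^\times$ turns $\nu$ into a local system $\cL_\nu$ of rank one.

We need four known facts, for which see \cite{characters}, especially \S7 and Appendix A.
\begin{enumerate}
\item[(M1)] The sheaf $(\bG_a^d)^*$ is represented by $\bG_a^d$. The point $(y_i)$ corresponds to the cover $z^p-z=\sum y_ix_i$.
\item[(M2)] Over an algebraically closed field, $H^\bullet_c(N,\cL_\nu)=0$ if $\nu\neq0$.
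\item[(M3)] Let $N\subseteq N^+$ be connected unipotent groups over an algebraically closed field, with $(N^+,N^+)\subseteq N$. A multiplicative class on $N$ extends to a multiplicative class on $N^+$ if its pullback by the commutator map $N^+\times N^+\to N$ is zero.
\item[(M4)] Over a finite field $k$, the trace function of $\cL_\nu$ is a linear character of $N(k)$, and it determines $\nu\in N^*(k)$.
\end{enumerate}

Suppose that $\tau:N^+\to\bG_a^d$ is a homomorphism over $S$ with kernel $N$, and that $\sigma$ is a section of $\tau$ as a map of schemes. A multiplicative class $\mu$ on $N^+$ that vanishes on $N$ equals $\tau^*\sigma^*\mu$, and $\sigma^*\mu$ is multiplicative. So we have an exact sequence of sheaves
\begin{equation}\label{e:exact}
0\longrightarrow(\bG_a^d)^*\longrightarrow(N^+)^*\longrightarrow N^*.
\end{equation}

\subsection{Families}
If $S$ is a $G$-variety, we let $G$ act on $G\times S$ by $g\cdot(h,s)=(ghg^{-1},gs)$.

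\begin{defin}
A {\em family} is a $G$-variety $S$ over $\bF_q$, with a $G$-stable closed subgroup scheme $N\subseteq G\times S$ and a class $\nu\in N^*(S)$, such that:
\begin{enumerate}[(i)]
\item Zariski locally on $S\otimes\bF$, the $S$-scheme $N$ is isomorphic to $\bA^n\times S$, for a fixed $n=n_S$;
\item the pullbacks of $\nu$ by the action and by the projection $G\times N\to N$ agree;
\item for each geometric point $s$, the stabilizer $H_s\subseteq G$ contains $N_s$.
\end{enumerate}
\end{defin}

Fix a geometric point $s$ of a family and omit it from the notation. Then $N$ is normal in $H$, and $\nu(hyh^{-1})=\nu(y)$ on $H\times N$. Put
\[
Z=\bigl\{z\in H \bigm| (H,z)\subseteq N,\ z^p\in N\bigr\}^\circ .
\]
The group $Z/N$ is central in $H/N$ and is a power of $\bG_a$. Consider the class $\nu((h,z))$ on $H\times Z$. The identities
\[
(h,zz')=(h,z)\cdot z(h,z')z^{-1},\qquad (hh',z)=h(h',z)h^{-1}\cdot(h,z)
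\]
show that it is multiplicative in each variable. By the invariance of $\nu$, it vanishes on $H\times N$ and on $N\times Z$. In view of \eqref{e:exact} and (M1), it is classified by a homomorphism of algebraic groups
\[
\vp:H\longrightarrow(Z/N)^*
\]
which is trivial on $N$. We set
\[
R=\ker\vp,\qquad N^+=(R\cap Z)^\circ .
\]
By (M3), the class $\nu$ extends to $N^+$.

\begin{defin}
The point $s$, or the pair $(N,\nu)$, is {\em terminal} if $N^+=N$. A family $S$ is {\em terminal} if all its geometric points are terminal, the groups $R_s$ are the fibers of a closed subscheme $R\subseteq G\times S$, and the numbers $\dim H_s$ and $[R_s:N_s]$ do not depend on $s$.
\end{defin}

\begin{lem}\label{l:terminal}
At a terminal point we have $R^\circ=N$, $H^\circ=Z$ and $H=ZR$.
\end{lem}

\begin{proof}
Suppose $R^\circ\neq N$. Then $R^\circ/N$ is a nontrivial connected normal subgroup of the nilpotent group $H/N$. Taking iterated commutators with $H/N$, we find in it a nontrivial connected subgroup that is central in $H/N$. Taking iterated $p$-th powers, we may assume that this subgroup is killed by $p$. It then lies in $N^+/N$, a contradiction. Thus $\vp$ has finite kernel on $H/N$. Since $(Z/N)^*$ is connected of dimension $\dim Z/N$, it follows that $\dim H=\dim Z$ and $\vp(Z)=\vp(H)$.
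\end{proof}

\section{Reduction process in families}\label{s:reduction}

\subsection{} A step of the process replaces a pair $(N_s,\nu_s)$ by all the extensions of $\nu_s$ to $N_s^+$. We first check that this can be done algebraically in $s$.

\begin{prop}\label{p:step}
Every nonempty family $S$ has a nonempty smooth $G$-stable open subset $U$ which either is terminal, or has the following properties for some $d\geq1$.
\begin{enumerate}[(1)]
\item The groups $N_s^+$ are the fibers of a closed subgroup scheme $N^+\subseteq G\times U$. Zariski locally on $U\otimes\bF$, there is a homomorphism $N^+\to\bG_a^d$ with kernel $N$ which has a section as a map of schemes, and $\nu$ extends to $N^+$.
\item The sheaf of extensions of $\nu$ to $N^+$ is represented by an affine morphism $\pi:U^+\to U$, which over $\bF$ is a Zariski locally trivial bundle with fiber $\bA^d$.
\item With the pullback of $N^+$ and the universal extension $\nu^+$, the variety $U^+$ is a family, and $\pi$ is $G$-equivariant.
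\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth irreducible open subset $U_0\subseteq S$, with generic point $\eta$ and function field $\kappa$. We shrink it several times, using \S\ref{ss:notation}. The stabilizers form a closed subgroup scheme $H$. The conditions $(H_s,z)\subseteq N_s$ and $z^p\in N_s$ are constructible, so we may assume that the $Z_s$ form a closed subgroup scheme $Z$. Over $\kappa$, the quotient $Z_\eta/N_\eta$ is a power of $\bG_a$ and the projection onto it has a section. We extend these data to $U_0$. Then $\vp$ is defined over all of $U_0$, by \eqref{e:exact} and (M1). Hence the $R_s$, and after shrinking the $N_s^+$, form closed subgroup schemes. We may assume that all these groups have constant dimension and a constant number of components.

Let $d=\dim N^+_\eta/N_\eta$. As before, there is a homomorphism $N_\eta^+\to\bG_a^d$ with kernel $N_\eta$ and with a section. The extensions of $\nu_\eta$ over $\overline\kappa$ form a torsor under $\overline\kappa^{\,d}$. Since $H^1(\kappa,\bG_a)=0$, one of them is defined over $\kappa$. We extend all this to $U_0$.

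Put $U=G\cdot U_0$. The translates $gU_0$, for $g\in G(\bF)$, cover $U\otimes\bF$, and the formation of $R_s$ and $N_s^+$ commutes with the action of $G$. So $U$ is terminal if $d=0$, and satisfies (1) otherwise. By \eqref{e:exact}, the sheaf in (2) is represented over $gU_0$ by $\bA^d\times gU_0$. Now (2) follows by \'etale descent of affine morphisms. Finally, $G$ acts on this sheaf by transport of structure, and the universal class is invariant by construction. The group $N_s^+$ fixes every point of $\pi^{-1}(s)$, because it lies in $H_s$ and inner automorphisms preserve multiplicative classes. This proves (3).
\end{proof}

\subsection{}\label{ss:list} We attach to each family $S$ an ordered list of terminal families. The empty family has the empty list. Otherwise choose $U$ as in Proposition \ref{p:step}. The list of $S$ begins with the list of $S\setminus U$. It continues with $U$ itself if $U$ is terminal, and with the list of $U^+$ if not. Since $n_S<n_{U^+}\leq\dim G$, the list is finite, by descending induction on $n_S$ and Noetherian induction on $S$.

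\begin{thm}[Reduction process]\label{t:reduction}
Let $X_1,\dots,X_r$ be the list of the family that consists of one point with $N=1$. Put $X=\bigsqcup X_i$ and $n_i=n_{X_i}$.
\begin{enumerate}[(1)]
\item If $x\neq x'$ are points of $X$ over an algebraically closed field, then $\nu_x$ and $\nu_{x'}$ differ on some connected subgroup of $N_x\cap N_{x'}$.
\item The variety $X_r$ is geometrically irreducible of dimension $n_r$, and $\dim X_i<n_i$ for $i<r$.
\end{enumerate}
\end{thm}

\begin{proof}
A point of $X$ is a chain of pairs that starts with the trivial pair and stops at its first terminal member, each pair being an extension of the previous $(N,\nu)$ to $N^+$. Two different chains have a last common member $(N,\nu)$, and they continue with different classes on $N^+$. This gives (1).

The number $n_S-\dim S$ is zero at the start and is unchanged on passing from $U$ to $U^+$. As long as we pass only to $U$ and $U^+$, the family stays geometrically irreducible, and these steps lead to $X_r$. The number becomes positive the first time we pass to a complement $S\setminus U$, and it never decreases. This gives (2).
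\end{proof}

The description by chains shows that the set of points of $X$, and the pairs attached to them, do not depend on any choices. We allow ourselves to {\em subdivide} the list, replacing some $X_i$ by a proper $G$-stable closed subvariety followed by its complement. The theorem remains true after a subdivision.

For the Heisenberg group of dimension $3$, for example, one gets $X_1=\bA^2$ with $N=G$, and $X_2=\bG_m$ with $N$ equal to the center.

\section{Fourier transforms along the reduction process}\label{s:fourier}

\subsection{Notation and terminology}\label{ss:categories}
For a variety $Y$, let $\cD(Y)$ be the bounded constructible derived category of $\ql$-sheaves on $Y\otimes\bF$, with its perverse $t$-structure. All functors are derived, and Tate twists are ignored.

Let $\alpha:Y'\to Y$ be a Zariski locally trivial bundle with fiber $\bA^n$. Then $\alpha^*$ is fully faithful. An object $M$ lies in its essential image if and only if $M\to\alpha^!\alpha_!M$ is an isomorphism, and this can be tested on the fibers of $\alpha$. The sheaf $\alpha_!\ql[2n]$ is Zariski locally constant of rank one. It is constant for the bundles we meet, since they are pulled back from smooth varieties, and we fix trivializations.

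Let $S$ be a family that occurs in the reduction process, or a $G$-stable locally closed subvariety of one over $\bF$. Define $\cC(S)\subseteq\cD(G\times S)$ to be the full subcategory of objects $M$ such that, in the evident notation for pullbacks,
\begin{equation}\label{e:equivariance}
M(ghg^{-1},gs)\cong M(h,s),\qquad M(yh,s)\cong\cL_\nu(y,s)\otimes M(h,s).
\end{equation}
The first isomorphism is on $G\times G\times S$ and the second is on $N\times G$. For the initial family we get $\cD_G(G)$.

Each condition says that a certain complex is a pullback along a bundle of affine spaces. So $\cC(S)$ is triangulated, the conditions can be tested over each orbit in $S$, and the isomorphisms are unique once they are normalized at $g=1$ and $y=1$. The maps involved are smooth. Hence the conditions are preserved by perverse truncation, and by the direct and inverse image functors for inclusions of $G$-stable subvarieties of $S$.

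We write $*$ for convolution with compact supports along $G$, relative to $S$, and we omit pullbacks along maps of the base from the notation. Let $e_S$ be the extension by zero of $\cL_\nu[2n_S]$ to $G\times S$. Then $e_S*M$ satisfies the second condition in \eqref{e:equivariance} for every $M$, and $e_S*M\cong M$ functorially if $M$ satisfies it. If $\nu_s$ and $\nu_{s'}$ differ on a connected subgroup of $N_s\cap N_{s'}$, then
\begin{equation}\label{e:orthogonal}
e_s*e_{s'}=0 .
\end{equation}
Indeed, each factor absorbs the analogous complex on that subgroup, and the convolution of those two complexes is zero by (M2).

\subsection{} Let $\cD,\cC_1,\dots,\cC_r$ be triangulated categories with $t$-structures. We say that $\cD$ is {\em glued} from $\cC_1,\dots,\cC_r$ if we are given full triangulated subcategories $0=\cD_0\subseteq\dots\subseteq\cD_r=\cD$, stable under truncation, and $t$-exact functors $\rho_i:\cD_i\to\cC_i$ with kernel $\cD_{i-1}$ which have fully faithful left and right adjoints. This is an iterated recollement in the sense of \cite[\S1.4]{bbd}. By \cite[1.4.26]{bbd}, the simple objects in the heart of $\cD$ then correspond bijectively to those in the hearts of the $\cC_i$.

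Let $\pr$ denote the projection from $G\times S$ to $G$, for any $S$.

\begin{thm}\label{t:gluing}
The category $\cD_G(G)$ is glued from $\cC(X_1),\dots,\cC(X_r)$. The functor $\rho_i$ is $M\mapsto e_{X_i}*M$, and its left adjoint is $\pr_!$. Every $M\in\cD_G(G)$ is an iterated extension of the objects $\pr_!(e_{X_i}*M)$.
\end{thm}

The proof rests on a form of Fourier inversion.

\begin{prop}\label{p:inversion}
Let $\pi:U^+\to U$ be as in Proposition \ref{p:step}, or the restriction of such a map to a $G$-stable locally closed subvariety of the base. Then $\pi_!:\cC(U^+)\to\cC(U)$ is a $t$-exact equivalence, with quasi-inverse $M\mapsto e_{U^+}*M$.
\end{prop}

Granting this, we prove the theorem for an arbitrary $\cC(S)$ and the list of $S$, by the induction of \S\ref{ss:list}. Let $j:U\to S$ and $i:S\setminus U\to S$ be the inclusions. By \S\ref{ss:categories}, the usual recollement restricts to a gluing of $\cC(S)$ from $\cC(S\setminus U)$ and $\cC(U)$. If $U$ is not terminal, we identify $\cC(U)$ with $\cC(U^+)$. The required filtration of $\cC(S)$ consists of the filtration of $\cC(S\setminus U)$, followed by the preimages under $j^*$ of the filtration of $\cC(U)$. The functors $\rho_i$ are composed of restrictions and convolutions with the $e_{U^+}$. Their left adjoints are composed of the functors $j_!$, $i_!$ and $\pi_!$. This gives the stated formulas, and the last assertion comes from the triangles $j_!j^*M\to M\to i_!i^*M$. Subdivisions are handled by the same recollement.

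\subsection{Proof of Proposition \ref{p:inversion}}
Both functors preserve the conditions \eqref{e:equivariance}, by base change. Over $N$, the complex $e_{U^+}$ is the pullback of $e_U[2d]$. Over a point of $N^+\setminus N$, it is a shift of a nontrivial multiplicative local system on the fiber $\bA^d$ of $\pi$. Therefore $\pi_!e_{U^+}\cong e_U$, and for $M\in\cC(U)$ the projection formula gives
\[
\pi_!(e_{U^+}*M)\cong e_U*M\cong M .
\]
Now let $M\in\cC(U^+)$, and let $\pi_1,\pi_2$ be the projections of $U^+\times_UU^+$. By base change,
\[
e_{U^+}*\pi_!M\cong\pi_{1!}(\pi_1^*e_{U^+}*\pi_2^*M).
\]
The fiber of the complex in parentheses at $(s,s')$ is $e_s*M_{s'}\cong e_s*e_{s'}*M_{s'}$, which vanishes for $s\neq s'$ by \eqref{e:orthogonal}. So this complex lives on the diagonal, and $e_{U^+}*\pi_!M\cong e_{U^+}*M\cong M$. All these isomorphisms are functorial.

For exactness we use the familiar argument for the Fourier--Deligne transform. By Artin's theorem \cite[4.1.2]{bbd}, direct image with compact supports along an affine morphism preserves ${}^p\cD^{\geq0}$. This applies to $\pi_!$. For the inverse functor we may work locally on $U$, with a section $\sigma$ of $N^+\to\bG_a^d$. Writing $N^+=\sigma(\bA^d)\cdot N$ and using $e_U*M\cong M$, we find
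\[
e_{U^+}*M\cong\mu_!\bigl(\sigma^*\cL_{\nu^+}\otimes\alpha^*M[2d]\bigr).
\]
Here $\alpha:\bA^d\times G\times U^+\to G\times U$ is the projection, which is smooth of relative dimension $2d$, and $\mu(y,h,s)=(\sigma(y)h,s)$ is affine. So the inverse functor preserves ${}^p\cD^{\geq0}$ as well. Since a $t$-structure is determined by this subcategory, both functors are $t$-exact. \qed

\section{Dual varieties for terminal families}\label{s:dual-terminal}

\subsection{} It remains to compute the categories $\cC(X_i)$. We do this in the present section.

\begin{thm}\label{t:terminal}
After a subdivision of the list, the following data exist over $\bF_q$ for each $i$:
\begin{itemize}
\item a geometric quotient $X_i\to P_i$ by $G$, such that $R\subseteq G\times X_i$ is smooth over $P_i$, of some relative dimension $m_i$;
\item a finite \'etale cover $\Gh_i\to P_i$;
\item a local system $\cE$ with finite monodromy on $R\times_{P_i}\Gh_i$, which may be zero on some components.
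\end{itemize}
They have the following property. If $\alpha$ and $\beta$ are the projections of $R\times_{P_i}\Gh_i$ to $G\times X_i$ and to $\Gh_i$, then
\[
\cD(\Gh_i)\longrightarrow\cC(X_i),\qquad L\longmapsto\alpha_*(\cE\otimes\beta^*L)[m_i]
\]
is a $t$-exact equivalence. The same holds over each point of $P_i(\bF)$.
\end{thm}

\subsection{} We begin with a single orbit. Let $x$ be a point of $X$ over any algebraically closed field, let $O$ be its orbit, and let $R_O\subseteq G\times O$ be the restriction of $R$. The category $\cC(O)$ is defined over that field as before.

\begin{lem}\label{l:orbit}
There are finitely many irreducible local systems $\cE_1,\dots,\cE_a$, each on a connected component of $R_O$, such that $\cC(O)$ consists of the finite direct sums of their shifts. The graded space $\Hom^\bullet(\cE_j,\cE_{j'})$ is $\ql$ for $j=j'$ and zero otherwise. The monodromy groups of the $\cE_j$ are finite $p$-groups. If $a=1$, then $R_x=N_x$.
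\end{lem}

\begin{proof}
We omit $x$ from the notation. Represent $\nu$ by a central extension $\ti N$ of $N$ by a finite subgroup $B\subset\bQ_p/\bZ_p$. The conjugation action of $H$ lifts uniquely to $\ti N$. The group $Q=\ti N\rtimes H$ acts on $G$, with $\ti N$ acting by left translations and $H$ by conjugation. Restriction to the fiber over $x$ identifies $\cC(O)$ with the summand of $\cD_Q(G)$ on which $B$ acts by a fixed faithful character. The objects of this summand vanish at every $g\in G$ for which $B\cap Q_g^\circ\neq1$, where $Q_g$ is the stabilizer.

The group $Q_g$ is the $B$-cover of $\{h\in H\mid(g,h)\in N\}$ with class $\nu((g,h))$. So $B\cap Q_g^\circ\neq1$ if and only if this class is nonzero on some connected subgroup. Suppose $g\notin H$. Theorem \ref{t:reduction}(1), applied to $x$ and $g^{-1}x$, gives a connected subgroup of $N\cap g^{-1}Ng$ on which $\nu((g,h))=\nu(ghg^{-1})-\nu(h)$ is nonzero. Suppose $g\in H$. Then the neutral component of the base of the cover is $Z$, by Lemma \ref{l:terminal}, and the class on $Z$ is $\vp(g)$. Thus $B\cap Q_g^\circ=1$ exactly when $g\in R$.

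Since $R/N$ is finite, $R$ is a finite union of $Q$-orbits, each open and closed. The group $Q_g^\circ$ is connected and unipotent, so the equivariant derived category of the orbit $Qg$ is the derived category of representations of the finite $p$-group $\pi_0(Q_g)$. It follows that $\cC(O)$ is semisimple. Up to shift, its simple objects are indexed by pairs $(g,\rho)$, where $g$ runs over representatives of the $Q$-orbits in $R$, and $\rho$ is an irreducible representation of $\pi_0(Q_g)$ on which $B$ acts by the given character. Every orbit occurs, because $B$ embeds in $\pi_0(Q_g)$. As $N$ is one of the orbits, this proves the last assertion.

The object indexed by $(g,\rho)$ lives on $G\times^H(Qg)\subseteq R_O$, which is connected, being an image of $G\times N$. It is the local system associated with $\rho$ and the $\pi_0(Q_g)$-torsor
\begin{equation}\label{e:torsor}
(G\times^HQ)/Q_g^\circ\longrightarrow(G\times^HQ)/Q_g=G\times^H(Qg).
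\end{equation}
So its monodromy is a finite $p$-group. It is irreducible because its endomorphisms are scalars.
\end{proof}

\subsection{} In general there is an obstruction to defining a local system over its field of moduli. For the $\cE_j$ it vanishes, and this is why a universal family exists.

\begin{lem}\label{l:descent}
Let $W$ be a geometrically connected variety over a perfect field $\kappa$ of characteristic $p$. Let $\cE$ be an irreducible local system on $W\otimes\overline\kappa$ whose monodromy is a finite $p$-group and whose isomorphism class is Galois invariant. Then $\cE$ comes from a local system with finite monodromy on $W$.
\end{lem}

\begin{proof}
Let $\Pi_0\subseteq\Pi$ be the geometric and arithmetic fundamental groups, and let $\rho$ be the representation of $\Pi_0$ given by $\cE$. Its degree $e$ and the order $o$ of its determinant are powers of $p$. Consider the group $\ti\Pi$ of pairs $(\gamma,A)\in\Pi\times GL_e(\ql)$ such that
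\[
(\det A)^o=1,\qquad A\rho(y)A^{-1}=\rho(\gamma y\gamma^{-1})\quad\text{for all } y\in\Pi_0 .
\]
By Schur's lemma only finitely many $A$ occur, and $\ti\Pi$ is a profinite central extension of $\Pi$ by $\mu_{eo}(\ql)$. The graph of $\rho$ is a closed normal subgroup of $\ti\Pi$. The quotient by it is a central extension of $\Gal(\overline\kappa/\kappa)$ by the $p$-group $\mu_{eo}(\ql)$. This extension splits, since $\kappa$ has cohomological $p$-dimension at most $1$ \cite[II.2.2]{serre}. The preimage in $\ti\Pi$ of a splitting is the graph of an extension of $\rho$ to $\Pi$.
\end{proof}

\subsection{Proof of Theorem \ref{t:terminal}}
By Noetherian induction, it suffices to treat some nonempty $G$-stable open subset of $X_i$. By Rosenlicht's theorem \cite{rosenlicht}, we may assume that there is a geometric quotient $X_i\to P_i$ with $P_i$ irreducible, and we are free to shrink $P_i$. Let $\kappa$ be its function field, and let $O$ be the fiber of $X_i$ over $\overline\kappa$. The variety $R_O=G\times^{H_x}R_x$ is smooth and equidimensional, so we may assume that $R\to P_i$ is smooth of constant relative dimension.

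The group $\Gal(\overline\kappa/\kappa)$ acts continuously on the finite set $\{\cE_1,\dots,\cE_a\}$ of Lemma \ref{l:orbit}. This defines a finite \'etale $\kappa$-scheme $\Xi$. We apply Lemma \ref{l:descent} over each residue field of $\Xi$, to the component on which the corresponding $\cE_j$ lives. The result is a local system $\cE$ with finite monodromy on $R\times_{P_i}\Xi$ whose geometric fibers are the $\cE_j$. After shrinking, $\Xi$ extends to a finite \'etale cover $\Gh_i\to P_i$, and $\cE$ extends to $R\times_{P_i}\Gh_i$.

We claim that, after further shrinking, the following holds for each $b\in P_i(\bF)$: as $\xi$ runs over the points of $\Gh_i$ above $b$, the sheaves $\cE_\xi$ run once through the list of Lemma \ref{l:orbit} for the orbit $X_b$. Indeed, the generic list was built from a point $x$, orbit representatives $g$, the groups $\pi_0(Q_g)$ and the torsors \eqref{e:torsor}. These data are defined over a finite extension of $\kappa$. So are the isomorphisms between the fibers of $\cE$ and the local systems indexed by the pairs $(g,\rho)$, since all monodromy groups are finite. All of them extend over a finite \'etale cover of a dense open subset of $P_i$. We may assume that the groups $R_x/N_x$, $\pi_0(H_x)$ and $\pi_0(Q_g)$ are constant on this cover. Then the elements $g$ represent the orbits in every fiber, and the torsors specialize to the torsors \eqref{e:torsor} of that fiber. The claim follows.

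Let $\Phi$ be the functor in the theorem. Over each $b\in P_i(\bF)$ it is an equivalence onto $\cC(X_b)$, by the claim and Lemma \ref{l:orbit}. In particular $\Phi$ takes values in $\cC(X_i)$. It is $t$-exact, because $\alpha$ is finite and $\beta$ is smooth of relative dimension $m_i$. It has the left adjoint
\[
M\longmapsto\beta_!\bigl(\cE^\vee\otimes\alpha^*M\otimes\beta^!\ql\bigr)[-m_i].
\]
Both functors, and the two adjunction morphisms, are compatible with base change on $P_i$. The adjunction morphisms are isomorphisms over each $b$, hence they are isomorphisms. \qed

\section{Dual varieties for general unipotent groups}\label{s:dual-general}

\subsection{} Put $\Gh=\bigsqcup\Gh_i$ and $P=\bigsqcup P_i$. On $G\times\Gh_i$, define $\cK$ to be the direct image with compact supports of $\cE[m_i]$ under the projection $R\times_{P_i}\Gh_i\to G\times\Gh_i$. For $b\in P_i$ and $x\in X_b$, set
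\[
\fdim(b)=\dim G/H_x+\tfrac12\dim H_x/N_x .
\]
This number depends only on $i$, and we also denote it by $f_i$.

We recall the definitions of \cite{foundations}. Convolution on $\cD_G(G)$ is commutative up to isomorphism, and its unit is the skyscraper sheaf $\delta$ at $1$. An object $c$ is a {\em closed idempotent} if there is a distinguished triangle
\begin{equation}\label{e:triangle}
u\longrightarrow\delta\longrightarrow c\longrightarrow u[1]
\end{equation}
with $u*c=0$. It is {\em minimal} if $c\neq0$ and $c*c'$ is isomorphic to $0$ or $c$ for every closed idempotent $c'$. The {\em $\bL$-packet} of a minimal $c$ is the set of indecomposable perverse objects $M$ with $c*M\cong M$. A {\em character sheaf} is a member of some $\bL$-packet.

For $M\in\cD_G(G)$, define
\[
\supp M=\{b\in P(\bF)\mid e_x*M\neq0\text{ for }x\in X_b\}.
\]
By equivariance, the condition does not depend on the choice of $x$.

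\begin{thm}\label{t:dual}
\begin{enumerate}[(1)]
\item The category $\cD_G(G)$ is glued from $\cD(\Gh_1),\dots,\cD(\Gh_r)$, the left adjoints being the functors $L\mapsto\pr_!(\cK\otimes L)$.
\item The minimal closed idempotents are the objects $c_b=\pr_!e_{X_b}$, for $b\in P(\bF)$. The $\bL$-packet of $c_b$ consists of the $\cK_\xi$ with $\xi$ above $b$. The $\cK_\xi$, for $\xi\in\Gh(\bF)$, are pairwise nonisomorphic.
\item Let $Y$ be a variety, and let $\cF\in\cD(G\times Y)$ be such that $\cF_y$ is a character sheaf for all $y\in Y(\bF)$. Write $\cF_y\cong\cK_{\xi(y)}$. Then $y\mapsto\xi(y)$ is a morphism on each stratum of some finite stratification of $Y$.
\item The supports of the closed idempotents are the closed sets of a Noetherian topology on $P(\bF)$. Each $P_i(\bF)$ is locally closed and inherits its Zariski topology. The space $P(\bF)$ is irreducible, and $P_r(\bF)$ is open and dense in it. We have $\dim P_i\leq\dim G-2f_i$, with equality exactly for $i=r$.
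\end{enumerate}
\end{thm}

Parts (a) and (b) of the theorem in the introduction follow from (1)--(3). Part (1) is the combination of Theorems \ref{t:gluing} and \ref{t:terminal}. We prove the other parts in turn.

\subsection{} Supports have the following properties. By Theorem \ref{t:gluing}, an object with empty support is zero. By commutativity, $\supp(M*M')\subseteq\supp M\cap\supp M'$. The support of $\delta$ is $P(\bF)$. If $V\subseteq X_i$ is $G$-stable and locally closed and $M\in\cC(V)$, then $\supp(\pr_!M)$ lies in the image of $V$, by \eqref{e:orthogonal}.

\begin{lem}\label{l:closed}
In a triangle \eqref{e:triangle}, we have $u*c=0$ if and only if $u$ and $c$ have disjoint supports. In that case the supports are complementary, and $c*M\cong M$ if and only if $\supp M\subseteq\supp c$.
\end{lem}

\begin{proof}
Suppose $u*c=0$, and let $O$ be the orbit of $x\in X(\bF)$. The object $e_O$ is simple in the semisimple category $\cC(O)$. So $e_O\to e_O*c$ is zero or split injective, and the same is true of $e_x\to e_x*c$. In the first case, convolve with $c$. The isomorphism $e_x*c\to e_x*c*c$ is then zero, so $e_x*c=0$. In the second case, convolve with $u$. Then $e_x*u$ is a summand of $e_x*c*u=0$. Hence the supports are disjoint. The remaining statements follow at once from the properties of supports.
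\end{proof}

\subsection{}\label{ss:packets} We prove (2). Let $O=X_b$, and let $O=O_s\to O_{s-1}\to\dots\to O_0$ be its images at the successive steps of the reduction process, so that $O_0$ is a point. Orbits of a unipotent group on an affine variety are closed. So, by induction, $O_j$ is affine and $O_{j+1}$ is closed in the affine variety $\pi^{-1}(O_j)$. The functor $\pr_!:\cC(O)\to\cD_G(G)$ is therefore composed of direct images along closed embeddings and of equivalences from Proposition \ref{p:inversion}. It is fully faithful and $t$-exact, with left adjoint $M\mapsto e_O*M$.

The adjunction morphism $M\to\pr_!(e_O*M)$ becomes an isomorphism after applying this left adjoint. So its target has support in $\{b\}$, and its cone has support in $\supp M\setminus\{b\}$. It follows that $\pr_!$ identifies $\cC(O)$ with the category of objects supported in $\{b\}$. Taking $M=\delta$, we also see from Lemma \ref{l:closed} that $c_b$ is a closed idempotent with support $\{b\}$.

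If $c$ is any closed idempotent, then $c*c_b$ is $c_b$ or $0$, according to whether $b\in\supp c$ or not. So $c_b$ is minimal. If $c$ is minimal and $b\in\supp c$, then $c\cong c*c_b\cong c_b$. By Lemma \ref{l:closed}, the $\bL$-packet of $c_b$ is the image under $\pr_!$ of the set of indecomposable perverse objects of $\cC(O)$. By Theorem \ref{t:terminal}, these are the $\cE_\xi[m_i]$ with $\xi$ above $b$, and their images are the $\cK_\xi$. Finally,
\begin{equation}\label{e:hom}
\Hom(\cK_{\xi'},\cK_\xi)\neq0\iff\xi'=\xi .
\end{equation}
This follows from full faithfulness if $\xi'$ also lies above $b$, and from the adjunction and $e_O*\cK_{\xi'}=0$ otherwise.

\subsection{} We prove (3). By Deligne's generic base change theorem \cite{deligne} and Noetherian induction, the set of $(y,\xi)$ with $\Hom(\cF_y,\cK_\xi)\neq0$ is constructible in $Y\times\Gh$. By \eqref{e:hom}, it is the graph of $y\mapsto\xi(y)$. The projection of this graph to $Y$ is bijective on $\bF$-points, so it induces purely inseparable extensions of residue fields. The residue fields are perfect, and hence the projection is a piecewise isomorphism.

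\subsection{} We prove (4). Call the support of a closed idempotent a closed set. Given two triangles \eqref{e:triangle}, Lemma \ref{l:closed} applied to $\delta\to c*c'$ and to $u*u'\to\delta$ shows that finite intersections and finite unions of closed sets are closed.

Let $c$ be a closed idempotent. The morphism $e_{X_i}\to e_{X_i}*c$ is an isomorphism over $\supp c$, and its target vanishes elsewhere. Restrict it to $\{1\}\times X_i$ and take cohomology in degree $-2n_i$. We get a global section of a constructible sheaf on $X_i$, and the support of this section is the preimage of $\supp c$. The support of a section is closed, so $\supp c$ meets each $P_i$ in a Zariski closed subset. In particular, closed sets satisfy the descending chain condition, and they define a Noetherian topology.

Theorem \ref{t:gluing} gives a triangle \eqref{e:triangle} in which $c\in\cD_i$ and $u$ is an iterated extension of objects of $\pr_!\cC(X_j)$ with $j>i$. By Lemma \ref{l:closed}, the set $P_1\cup\dots\cup P_i$ is closed. After a subdivision over $\bF$, the same argument applies to $P_1\cup\dots\cup P_{i-1}\cup Y$ for any Zariski closed $Y\subseteq P_i$. So $P_i$ is locally closed and has its Zariski topology, and $P_r$ is open.

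Now let $u\neq0$ come from a closed idempotent, and suppose that $\supp u$ misses $P_r$. Let $V_i\subseteq X_i$ be the preimage of $\supp u$, an open subset. Then $e_{X_i}*u$ is the extension by zero of $e_{V_i}$. By Theorem \ref{t:gluing}, the stalk of $u$ at $1$ is an iterated extension of the complexes $R\Gamma_c(V_i,\ql)[2n_i]$ with $i<r$. These lie in negative degrees, by Theorem \ref{t:reduction}(2). Hence $\Hom(u,\delta)=0$. This is absurd, because $e_x*u\to e_x$ is an isomorphism for $x$ above $\supp u$. So the irreducible set $P_r$ is dense.

Lastly, $\dim G-2f_i=n_i-\dim G/H_x$ and $\dim P_i=\dim X_i-\dim G/H_x$. The assertion on dimensions is thus Theorem \ref{t:reduction}(2). This completes the proof of Theorem \ref{t:dual}.

\section{Base change maps}\label{s:base}

\subsection{} Let $k\supseteq\bF_q$ be a finite field. For a $k$-point $s$ of a family, let $\chi_s$ be the linear character of $N_s(k)$ defined by $\nu_s$, extended by zero to $G(k)$. Then $\eps_s=\chi_s/\abs{N_s(k)}$ is an idempotent in the group algebra of $G(k)$.

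Let $s\in U(k)$, with $U$ nonterminal as in Proposition \ref{p:step}. By Lang's theorem, $\pi^{-1}(s)$ has $\abs{k}^d=[N_s^+(k):N_s(k)]$ points over $k$. By (M4) they give distinct extensions of $\chi_s$ to $N_s^+(k)$, hence all of them. So the corresponding idempotents are orthogonal and add up to $\eps_s$. By induction, the $\eps_x$ with $x\in X(k)$ are orthogonal idempotents with sum $1$.

For $b\in P(k)$, the set $X_b(k)$ is nonempty by Lang's theorem, and $\eps_b=\sum_{x\in X_b(k)}\eps_x$ is a central idempotent. We obtain a partition of $\Irr G(k)$ into nonempty sets $\Irr_b(k)$. Here $\Irr_b(k)$ consists of the characters whose restriction to $N_x(k)$ contains $\chi_x$ for some $x\in X_b(k)$. These sets are the $\bL$-packets of characters introduced in \cite{characters}.

\begin{thm}\label{t:base}
\begin{enumerate}[(1)]
\item There is a $\Gal(k/\bF_q)$-equivariant bijection $\Gh(k)\to\Irr G(k)$ which maps the fiber over each $b\in P(k)$ onto $\Irr_b(k)$.
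\item Each character in $\Irr_b(k)$ has degree $\gamma\cdot\abs{k}^{\fdim(b)}$, where $\gamma^2$ is an integral power of $p$ and $[R_x:N_x]^{-1}\leq\gamma\leq1$ for $x\in X_b$.
\item If $G$ is easy, then $\Gh=P$, and one can take $\cE=\cL_\nu$. The only element of $\Irr_b(k)$ is
\begin{equation}\label{e:character}
\abs{k}^{\frac12\dim H_x/N_x}\sum_{x\in X_b(k)}\chi_x ,
\end{equation}
and the sum is $(-1)^{m_i}$ times the trace function of $\cK_b$, where $b\in P_i$.
\item If $G$ is an algebra group and $k\subseteq k'$, then the inclusion $\Gh(k)\subseteq\Gh(k')$ corresponds to the base change map $T_k^{k'}$ of \cite{base}.
\end{enumerate}
\end{thm}

In view of (1), the inclusions $\Gh(\bF_{q^m})\subseteq\Gh(\bF_{q^n})$ define bijective base change maps with limit $\Gh(\bF)$. So parts (c) and (d) of the theorem in the introduction follow. Formula \eqref{e:character} takes the place of Kirillov's character formula. Since $X$ and $\Gh$ have finitely many pieces, we also get:

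\begin{cor}\label{c:degrees}
The size of the $\bL$-packets of $G(k)$ and the number of its distinct character degrees are bounded independently of $k$. The number of irreducible characters of $G(k)$ of a given functional dimension is the number of $k$-points of a variety that does not depend on $k$. If $G$ is easy, then for all $k$ and all $s\in\bC$,
\[
\sum_{\chi\in\Irr G(k)}\chi(1)^{-s}=\sum_{i=1}^r\abs{\Gh_i(k)}\cdot\abs{k}^{-sf_i}.
\]
\end{cor}

\subsection{} We use two theorems of Boyarchenko \cite{sheaves}. First, the trace functions of the character sheaves that are stable under the Frobenius of $k$ form a basis of the space of class functions on $G(k)$. Second, the $\bL$-packets of character sheaves on an easy group are singletons.

By the first result and Theorem \ref{t:dual}(2), the trace functions $t_\xi$ of the $\cK_\xi$, for $\xi\in\Gh(k)$, form a basis of the class functions. The Galois group permutes them as it permutes the points $\xi$, because $\cK$ is defined over $\bF_q$. Let $\xi$ lie above $b$. Up to sign, $t_\xi$ is the sum over $x\in X_b(k)$ of the trace functions of $\cE_\xi$ on $G\times\{x\}$. The term indexed by $x$ transforms by $\chi_x$ under left translation by $N_x(k)$, since the normalized isomorphism in \eqref{e:equivariance} is unique and so is defined over $k$. Hence $\eps_b*t_\xi=t_\xi$.

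It follows that the $t_\xi$ with $\xi$ above $b$ form a basis of the span of $\Irr_b(k)$. The stabilizer of $b$ in $\Gal(k/\bF_q)$ thus permutes two bases of one vector space. This group is cyclic, and finite sets with an action of a cyclic group are determined by their permutation characters. So there is an equivariant bijection between the two bases. We choose one for a single $b$ in each Galois orbit and transport it to the others. This proves (1).

\mbr

For (2), let $\chi\in\Irr_b(k)$. The orthogonal idempotents $\eps_x$ are permuted by $G(k)$, so they define a system of imprimitivity. Hence $\chi$ is induced from an irreducible character $\theta$ of $H_x(k)$ lying over $\chi_x$, for some $x\in X_b(k)$. We omit $x$ from the notation. The irreducible characters of $Z(k)$ over $\chi_x$ are Heisenberg. Their commutator pairing on $(Z/N)(k)$ is given by $\vp$, so its radical is the group $E$ of $k$-points of $(R\cap Z)/N$. They therefore have degree $h=(\abs{k}^{\dim H/N}/\abs{E})^{1/2}$. Put $j=[H(k):Z(k)]$. Then
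\[
h\leq\theta(1)\leq jh,\qquad [G(k):H(k)]=\abs{k}^{\dim G/H}/j .
\]
By Lemma \ref{l:terminal}, $j\abs{E}\leq[R:N]$. As $\chi(1)$ is a power of $p$, this proves (2).

\mbr

Let $G$ be easy. By the second result above and Lemma \ref{l:orbit}, we have $\Gh=P$ and $R=N$, and we may take $\cE=\cL_\nu$. By (1) and (2), the set $\Irr_b(k)$ has one element $\chi$, of degree $\abs{k}^{\fdim(b)}$. So $\eps_b=\chi(1)\chi/\abs{G(k)}$, which gives \eqref{e:character}. The last assertion of (3) is the trace formula.

\subsection{} We turn to (4), beginning with linear characters. For an easy group, (3) shows that a linear character has $N_x=G$. So it is the trace function of a multiplicative class on $G$, which is unique by (M4). We may apply this to any algebra group over $k$.

Let $G=1+A$ over $k$, and let $\theta$ be a linear character of $G(k)$, with class $\la$. We claim that the trace function of $\la$ over $k'$ is $\theta\circ N_{k'/k}$, where $N_{k'/k}$ is the norm map of \cite[\S4]{base}. Put $s=[k':k]$ and $\ti A=k\oplus A$. A basis of $k'$ over $k$ gives an embedding $\iota:\Res_{k'/k}G\to1+M_s(A)$. The norm is the composite of $\iota$ with
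\[
GL_s(\ti A)\longrightarrow K_1(\ti A)=k^\times\times G(k)^{ab}\longrightarrow G(k)^{ab}.
\]
Let $\ti\theta$ be the pullback of $\theta$ to $GL_s(\ti A)$. Its restriction to $1+M_s(A)$ comes from a class $\la_s$, which restricts to $\la$ on each diagonal copy of $G$. For $i\neq j$, the restriction of $\ti\theta$ to the algebra group $1+M_s(A)+ke_{ij}$ also comes from a class, and that class extends $\la_s$. So $\la_s$ is invariant under conjugation by $1+\bF e_{ij}$, and hence by $SL_s(\bF)$. Over $\bF$ we have $\Res_{k'/k}G=G^s$, and $\iota$ is conjugate under $SL_s(\bF)$ to the diagonal embedding. Thus $\iota^*\la_s$ is the sum of the pullbacks of $\la$ from the $s$ factors. Its trace function on $(\Res_{k'/k}G)(k)=G(k')$ is the trace function of $\la$ over $k'$. This proves the claim.

\mbr

Now let $\chi\in\Irr_b(k)$. There are an algebra subgroup $L\subseteq G$ and a linear character $\theta$ of $L(k)$ such that
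\begin{equation}\label{e:monomial}
T_k^{k'}(\chi)=\Ind_{L(k')}^{G(k')}(\theta\circ N_{k'/k})\qquad\text{for all }k'\supseteq k .
\end{equation}
Indeed, \cite[\S6.1]{base} defines base change by induction from the strongly Heisenberg case. In that case one takes for $L$ the preimage of a Lagrangian subspace, as in \cite[\S5.2]{base}. The two sides of \eqref{e:monomial} then have the same degree, and the radical of the commutator pairing acts on them by the same character \cite[\S5.3]{base}. So they are equal.

Let $\la$ be the class of $\theta$. By Mackey's formula there is $x\in X_b(k)$ such that $\theta$ and $\chi_x$ agree on $(L\cap N_x)(k)$. By (M4), the class $\la-\nu_x$ vanishes on $(L\cap N_x)^\circ$. Being multiplicative, it vanishes on all of $L\cap N_x$ over some finite extension of $k$. For every $k''$ containing this extension, the claim, \eqref{e:monomial} and Mackey's formula show that $T_k^{k''}(\chi)\in\Irr_b(k'')$.

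Finally, let $k'$ be arbitrary, and let $T_k^{k'}(\chi)\in\Irr_{b'}(k')$. We apply what was just proved both to $\chi$ and to $T_k^{k'}(\chi)$, with the same large $k''$. Since $T_k^{k''}=T_{k'}^{k''}\circ T_k^{k'}$, we get $b'=b$. This completes the proof of Theorem \ref{t:base}.

\subsection{} For easy groups, the base change maps commute with all automorphisms of $G$ over $\bF_q$. We end by showing that no choice in Theorem \ref{t:base}(1) achieves this in general.

\begin{prop}\label{p:example}
For every $q$ there is a connected unipotent group $G$ over $\bF_q$ which admits no injective base change maps that respect $\bL$-packets and commute with the automorphisms of $G$ over $\bF_q$.
\end{prop}

\begin{proof}
Let $M=\bF_p[x_1,x_2,y]/(x_1,x_2,y)^2$ and $F=1+y$. Give $V=M\otimes\bG_a$ the $\bF_q$-structure with Frobenius $F\otimes\Fr$. Let $V^\vee$ be the dual vector space, and let $\wp:V\to V$ be induced by $z\mapsto z^p-z$ on $\bG_a$. Define $G=V\times V^\vee\times\bG_a$, with
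\[
(v,w,z)(v',w',z')=(v+v',\,w+w',\,z+z'+\langle\wp v,w'\rangle).
\]
The group $\Pi$ generated by $1+x_1$ and $1+x_2$ acts on $G$ over $\bF_q$.

The last factor $\bG_a$, with the class $1\in\bG_a^*$, is a $G$-invariant terminal pair. Its $\bL$-packet over $k$ consists of the characters on which this factor acts through a fixed nontrivial character of $\bF_p$ composed with the trace. These are Heisenberg. For $k=\bF_{q^n}$, the radical of their commutator pairing is $E^{F^n}$, where $E=M\oplus M^\vee$, and $E\times\{0\}$ is a subgroup of $G$. So the packet is identified with the character group of $E^{F^n}$, compatibly with $\Pi$ and with the Galois action.

For $n=1$, the group $\Pi$ acts trivially on $M^F$, which has dimension $3$. The invariant characters of $(M^\vee)^F$ form the space $(M/yM)^\Pi$, of dimension $2$. So the packet has $p^5$ elements fixed by $\Pi$. For $n=p$ we have $F^p=1$, and the characters of $E$ fixed by both $\Pi$ and $F$ form the space $(M^\vee)^{\Pi,F}\oplus M^{\Pi,F}$, of dimension $1+3$. A base change map with the stated properties would inject a set with $p^5$ elements into a set with $p^4$ elements.
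\end{proof}

\end{document}
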